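# Stable reduction for surfaces and projectivity of their moduli over ℤ[1/30]

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove stable reduction for log canonical surface pairs in residue characteristic $p>5$, in both equal and mixed characteristic. For stable surfaces, all reflexive powers of the relative canonical sheaf of the resulting family commute with base change. Consequently the moduli stack of stable surfaces is proper over $\mathbb Z[1/30]$, and its coarse space is projective. The proof does not use semistable reduction. We show instead that a height on models attains its minimum over all finite extensions of the ground field.

## 1. Introduction

A *stable surface* is a connected projective surface with semi-log canonical (slc) singularities and ample canonical class. The stack $\overline{\mathcal M}_{2,v}$ parametrizes flat families $X\to B$ of stable surfaces with $K^2=v$ that satisfy *Kollár's condition*: every $\omega_{X/B}^{[m]}$ commutes with base change.

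Patakfalvi [P1] showed that in flat families of normal varieties even $\omega_{X/B}$ need not commute with base change. He explained his examples as having the wrong limit, the right one being supplied by stable reduction. In characteristic zero the right limit always exists. In positive and mixed characteristic its existence has been open, already for surfaces.

Throughout, $R$ is a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$ of characteristic $p>5$. For a finite extension $L/K$, let $R_L$ be its valuation ring.

**Theorem A (stable reduction).** Let $(X,\Delta)$ be a projective, geometrically integral, geometrically log canonical (lc) surface pair over $K$. Assume that $\Delta$ is an effective $\mathbb Q$-divisor and $K_X+\Delta$ is ample. Then there are a finite extension $L/K$ and a normal, flat, projective $R_L$-scheme $\mathcal X$ with generic fibre $X_L$ such that, writing $\Delta$ also for its closure:

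1. the special fibre $\mathcal X_0$ is reduced;
2. $K_{\mathcal X}+\Delta$ is $\mathbb Q$-Cartier and ample;
3. $(\mathcal X,\Delta+\mathcal X_0)$ is lc.

These properties persist under every further finite extension of $L$.

**Theorem B.** For every $v$, the stack $\overline{\mathcal M}_{2,v}$ is proper over $\mathbb Z[1/30]$, and its coarse moduli space is projective over $\mathbb Z[1/30]$.

**Corollary C.**

1. Every smooth projective surface over $K$, of any Kodaira dimension, has after a finite extension a projective model $\mathcal W$ with $(\mathcal W,\mathcal W_0)$ lc and $\mathcal W_0$ slc.
2. Every stable surface over a number field $F$ extends to a family of stable surfaces over $\mathcal O_{F'}[1/30]$, for some finite extension $F'/F$.

### Previous results

In characteristic zero these results are due to Kollár–Shepherd-Barron, Alexeev and Kollár; see [KSB, K2]. Hacon and Kovács [HK] obtained properness over algebraically closed fields whose characteristic exceeds a constant depending on $v$. Chung [Ch] recovered this using log canonical models.

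Over $\mathbb Z[1/30]$, the stack is separated and of finite type, with finite diagonal [BMP, §10]. Properness was known only conditionally. Arvidsson, Bernasconi and Patakfalvi [ABP], building on Posva [Po], proved it assuming a locally stable reduction conjecture. Patakfalvi [P2] proved projectivity assuming inversion of adjunction, since established in [BMP, Corollary 10.1], and the existence of stable limits. For recent work on the difficulties of wild base change, see [BP].

What is new here is the existence of stable limits for every $p>5$ and every volume, with arbitrary wild ramification. We do not claim semistable reduction with normal crossing fibres. The analogue of Theorem B for threefold pairs is false in every positive characteristic [K3].

### Method

Over each $L$, the minimal model program gives a canonical model $\mathcal X_L$, whose special fibre may be non-reduced. We attach a height to every polarized model and prove three things.

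* The model $\mathcal X_L$ is the unique minimizer over $L$, and the heights are bounded below independently of $L$ (§3).
* One fixed multiple of the log canonical divisor is base point free on all the $\mathcal X_L$ (§4). They therefore come from points of a single group $\mathrm{GL}_{n+1}(\overline K)$.
* The height attains its infimum on this group (§5).

A minimizer can be taken to have reduced special fibre, and it is then the stable model.

The height is the non-Archimedean Mabuchi functional [BHJ]. Its minimization by canonical models is an idea of Odaka [Od] and Wang–Xu [WX]. Section 5 is in the spirit of Paul's description of the K-energy on Bergman metrics [Pa]. Taking the canonical model before any base change is also the starting point of [Ch].

## 2. Preliminaries

Let $\pi$ and $\pi_L$ be uniformizers of $R$ and $R_L$. Put $e_L=[L:K]$, which is also the ramification index. Normalize the valuation on $\overline K$ by $\operatorname{val}\pi=1$, and let $\overline R$ be its valuation ring.

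A *model over $L$* is a normal, flat, projective $R_L$-scheme with generic fibre identified with $X_L$. Divisors on $X_L$ and their closures are denoted by the same letter. CM means Cohen–Macaulay.

We use the following known results. In (F1) and (F3), threefolds are quasi-projective over some $R_L$.

**(F1) Resolution and MMP** [BMP, §§2, 9]. Threefolds have projective log resolutions, and lc pairs have $\mathbb Q$-factorial dlt modifications. For a projective $\mathbb Q$-factorial dlt pair with big log canonical divisor, the MMP ends with a minimal model. An intersection of lc centres is a union of lc centres [ABP, §2].

**(F2) Semiampleness.** A nef log canonical divisor on a projective slc surface over $k$ is semiample [Ta]. A line bundle on a projective $R_L$-scheme is semiample if it is so on both fibres [CT, Wi].

**(F3) Depth.**

(a) Let $(\mathcal Y,\Theta)$ be a dlt threefold and $N$ a Weil divisor. If $N+\Theta'$ is $\mathbb Q$-Cartier for some $0\le\Theta'\le\Theta$, then $\mathcal O(N)$ is CM [BK, Theorems 3 and 17].

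(b) If $(\mathcal Y,\mathcal Y_0)$ is lc and a closed point $y\in\mathcal Y_0$ lies on a one-dimensional minimal lc centre of $\mathcal Y$, then $\mathcal Y$ is CM at $y$ [ABP, Introduction].

**(F4) Surface singularities** [K1, 2.31, §§3.3, 4.1]. Let $(S,\Sigma+\Delta)$ be an excellent lc surface germ with $\Sigma\ne0$ reduced. Then $S$ is $\mathbb Q$-factorial, and either $\Sigma$ is regular, or $\Sigma$ is nodal and $\Delta=0$. When $\Delta=0$ there are three cases:

* *plt:* the different has coefficient $1-1/n$, and $n(K_S+\Sigma)$ is Cartier;
* *nodal:* $K_S+\Sigma$ is Cartier;
* *dihedral:* $\Sigma$ is regular, the different has coefficient $1$, and $2(K_S+\Sigma)$ is Cartier.

In particular, if $(\mathcal Y,\Delta+E)$ is an lc threefold and $E$ is a reduced $S_2$ divisor, then $(E,\operatorname{Diff}_E\Delta)$ is slc.

**(F5) Boundedness** (Alexeev; [HK, Theorems 1 and 2]). Consider projective slc surface pairs over $k$ with ample log canonical divisor and coefficients in a fixed DCC set of rationals. Their volumes form a DCC set. For fixed volume, a fixed multiple of the log canonical divisor is very ample.

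**(F6) Reduced fibre theorem** ([BLR]; [Te, Theorem 3.5.5]). Let $\mathcal U\to S$ be flat and of finite type, with $S$ integral and Noetherian and with geometrically reduced generic fibre. There are an alteration $S'\to S$ and a finite morphism $\mathcal V\to\mathcal U\times_SS'$, an isomorphism over a dense open subset of $S'$, such that $\mathcal V\to S'$ is flat with geometrically reduced fibres.

In particular, every model acquires a reduced special fibre after a finite base change and normalization.

**Proposition 2.1.** Let $(X,\Delta)$ be as in Theorem A. For every $L$ there is a unique model $\mathcal X_L$ such that, with $E$ its reduced special fibre, $(\mathcal X_L,\Delta+E)$ is lc and $K_{\mathcal X_L}+\Delta+E$ is ample.

We call $\mathcal X_L$ the *canonical model over $L$*.

*Proof.* Take a log resolution of any model. Let $\Theta$ be the sum of the strict transform of $\Delta$, the horizontal exceptional divisors and the reduced special fibre. Run the MMP to reach a minimal model $(\mathcal W,\Theta)$.

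On the generic fibre we started with the pullback of $K_X+\Delta$ plus an effective exceptional divisor. So the generic fibre of $\mathcal W$ maps to $X_L$, and on it $K_{\mathcal W}+\Theta$ is the pullback of $K_X+\Delta$.

By (F3a), the reduced special fibre of $\mathcal W$ is CM. By (F4) and (F2), $K_{\mathcal W}+\Theta$ is semiample on it. It is then semiample on $\mathcal W_0$, because a power of Frobenius factors through the reduction. By (F2) it is semiample on $\mathcal W$, and its ample model is $\mathcal X_L$.

Two such models have the same log canonical ring, as one sees on a common resolution. This gives uniqueness. ∎

## 3. A height on models

In §§3–5 we treat the following special case.

> $(*)$ $X$ is smooth, the boundary is a reduced simple normal crossing divisor $\Gamma$, and $K_X+\Gamma$ is ample. Moreover, $X$ has a finite cover by open sets $U_j$ with étale coordinates $x_j,y_j$ such that $\Gamma\cap U_j\subset\{x_jy_j=0\}$.

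Fix a nonzero rational $2$-form $\theta$ on $X$ and put $D=\operatorname{div}\theta+\Gamma$. On a model $\mathcal Y$ over $L$, let $K_{\mathcal Y}$ be the divisor of $\theta$ as a rational section of $\omega_{\mathcal Y/R_L}$. Put
$$\kappa_{\mathcal Y}=K_{\mathcal Y}+\Gamma+(\mathcal Y_0)_{\rm red}-\mathcal Y_0 .$$
These Weil divisors are compatible with pushforward between models over $L$. We write $H_L=\kappa_{\mathcal X_L}$, which is ample.

A *polarization* of $\mathcal Y$ is a nef $\mathbb Q$-Cartier $\mathbb Q$-divisor whose restriction to the generic fibre equals $D_L$. Fix a model $\mathcal P$ over $K$ with an ample polarization $P$.

For a vertical divisor $V=\sum a_FF$ and $\mathbb Q$-Cartier divisors $A,B$, put $V\cdot A\cdot B=\sum a_F(A|_F\cdot B|_F)$. The *height* of a polarized model $(\mathcal Y,A)$ over $L$ is
$$M(\mathcal Y,A)=\frac1{e_L}\Big[(A-P)\cdot(A^2+AP+P^2)+3(\kappa_{\mathcal Y}-A)\cdot A^2\Big].\tag{1}$$
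The first term is computed on any model dominating $\mathcal Y$ and $\mathcal P$. By the projection formula, $M$ is unchanged when $A$ is pulled back to a higher model over $L$. Put
$$h(L)=M(\mathcal X_L,H_L).$$

**Lemma 3.1.** If $A$ is an ample polarization of a model $\mathcal Y$ over $L$, then $M(\mathcal Y,A)\ge h(L)$. Equality implies $\mathcal Y=\mathcal X_L$.

*Proof.* Let $\mathcal W$ be the normalized graph of $\mathcal Y\dashrightarrow\mathcal X_L$. On $\mathcal W$ put $H=H_L$ and $V=H-A$. The coefficients of $\kappa_{\mathcal W}-H$ are log discrepancies of the lc pair $(\mathcal X_L,\Gamma+E)$, so $\kappa_{\mathcal W}\ge H$. Therefore
$$e_L\big(M(\mathcal Y,A)-h(L)\big)\ge -V\cdot(A^2+AH+H^2)+3V\cdot A^2=-V^2\cdot(2A+H).$$

The divisor $2A+H$ is ample on $\mathcal W$. Apply Zariski's lemma on the normalization of a general member of a very ample multiple of it. This shows that the right side is nonnegative, and that it vanishes only if $V\in\mathbb Q\,\mathcal W_0$. In that case $A\sim_{\mathbb Q}H$ on $\mathcal W$, so their ample models $\mathcal Y$ and $\mathcal X_L$ agree. ∎

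**Lemma 3.2.** Let $(\mathcal Y,A)$ be a polarized model over $L$. Let $L'/L$ be finite, and let $\rho:\mathcal Y'\to\mathcal Y$ be the normalized base change.

(a) If $L'/L$ is normal, possibly inseparable, then $\kappa_{\mathcal Y'}\le\rho^*\kappa_{\mathcal Y}$ and $M(\mathcal Y',\rho^*A)\le M(\mathcal Y,A)$.

(b) If $\mathcal Y_0$ is reduced, then $\mathcal Y'=\mathcal Y\otimes R_{L'}$, and both are equalities for every $L'$.

*Proof.* By the projection formula, it suffices to compare the divisors $\kappa$. In (b), the base change has smooth generic fibre and reduced special fibre, so it is normal. The relative dualizing sheaf commutes with flat base change, which gives equality.

For (a), let $\mathcal O$ be the local ring at a generic point of $\mathcal Y_0$. Let $z$ be a uniformizer and $\theta_0$ a generator of $\omega_{\mathcal Y/R_L}$ there. Then $\omega_{\mathcal Y/R_L}((\mathcal Y_0)_{\rm red}-\mathcal Y_0)$ is generated by $(\pi_L/z)\theta_0$.

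The normalization $\mathcal O'$ of $\mathcal O\otimes R_{L'}$ is a semilocal principal ideal domain. Let $\mathfrak j$ be its Jacobson radical, and let $f\theta_0$ generate $\omega_{\mathcal Y'/R_{L'}}((\mathcal Y'_0)_{\rm red}-\mathcal Y'_0)$ over $\mathcal O'$. We must show that $f\in(\pi_L/z)\mathcal O'$.

Duality for the normalization gives $\omega_{\mathcal O'/R_{L'}}\subset(\mathcal O\otimes R_{L'})\theta_0$. In other words,
$$\pi_{L'}^{-1}f\,\mathfrak j\subset\mathcal O\otimes R_{L'}.$$
The group $\operatorname{Aut}(L'/L)$ preserves $f\mathcal O'$ and is transitive on the maximal ideals of $\mathcal O'$. So if the claim fails at one maximal ideal, it fails at all of them, and $\pi_L/(zf)\in\mathfrak j$. Then
$$z^{-1}\cdot(\pi_L/\pi_{L'})\in\mathcal O\otimes R_{L'}.$$
But $\pi_L/\pi_{L'}\notin\pi_LR_{L'}$, so this element belongs to an $R_L$-basis of $R_{L'}$. Hence $z^{-1}\in\mathcal O$, a contradiction. ∎

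**Lemma 3.3.** The infimum $h_\infty=\inf_Lh(L)$ is finite.

*Proof.* Choose $r$ such that $\mathcal O(rP)$ is invertible and generated by finitely many nonzero sections $\sigma$, viewed as rational functions. For each of them write
$$\sigma\theta^r=a_j\,(d\log x_j\wedge d\log y_j)^r,\qquad a_j\in\mathcal O(U_j).$$

The $U_j$ cover the proper variety $X$. So the closure of the image of $(a_j)_j:X\dashrightarrow\prod_j\mathbb P^1$ misses $(\infty,\dots,\infty)$. Thus $1=\Phi((a_j^{-1})_j)$ for a polynomial $\Phi$ over $K$ without constant term. Consequently there is an integer $c\geq0$ such that every real valuation $w$ of $K(X)$ extending $\operatorname{val}$ satisfies
$$\max_jw(a_j)\ge-cr.$$
Choose one $c$ that works for all the $\sigma$.

Let $\mathcal Y$ be a model with reduced special fibre over any $L$. At a generic point of $\mathcal Y_0$ it is smooth over $R_L$. There every nonzero rational function has the form $x=\pi_L^bu$ with $u$ a unit, so the relative form $d\log x=du/u$ is regular. It follows that
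$$\operatorname{div}(\pi^{cr}\sigma)+r\kappa_{\mathcal Y}\ge0 .$$

By (F6) and Lemma 3.2(a), this inequality holds on every model, in particular on $\mathcal X_L$. Since the $\sigma$ generate $\mathcal O(rP)$, we get $H_L-P\ge-c\operatorname{div}\pi$ on a common model. As $H_L$ and $P$ are nef, (1) gives $h(L)\ge-3cD^2$. ∎

## 4. A bound that is uniform in the field

**Proposition 4.1.** There is an integer $r>0$ such that $rH_L$ is Cartier and base point free for every finite extension $L/K$.

*Proof.* Write $\mathcal X=\mathcal X_L$, $H=H_L$, $\mathcal X_0=\sum m_iE_i$ and $E=\sum E_i$. "Uniform" means independent of $L$.

**Step 1: a filtration of the special fibre.** Let $d=\operatorname{lcm}(m_i)$ and $\Theta=\Gamma+E-\frac1d\mathcal X_0$. The pair $(\mathcal X,\Theta)$ is dlt, because its generic fibre is snc and it has no vertical lc centre. By (F3a), $\mathcal O(aH)$ is CM for every integer $a$. So are the sheaves
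$$\mathcal F_j=\mathcal O\big(-\lceil\tfrac jd\mathcal X_0\rceil\big),\qquad 0\le j\le d,$$
since $0\le\lceil\frac jd\mathcal X_0\rceil-\frac jd\mathcal X_0\le\Theta$.

Thus $\mathcal O_{\mathcal X_0}$ is filtered by the $\mathcal O_E$-modules $\mathcal G_j=\mathcal F_j/\mathcal F_{j+1}$ for $0\le j<d$. Each is zero or CM of dimension two. In particular $\mathcal G_0=\mathcal O_E$ is CM.

The support of $\mathcal G_j$ is the union of those $E_i$ for which $jm_i/d\in\mathbb Z$. Comparing orders along the $E_i$ shows that
$$\mathcal G_j^{\otimes d}\longrightarrow\mathcal O_E,\qquad f_1\otimes\dots\otimes f_d\longmapsto f_1\cdots f_d/\pi_L^{\,j},\tag{2}$$
is well defined and is an isomorphism at the generic points of this support.

**Step 2: the reduced fibre is bounded.** By (F4), $(E,\operatorname{Diff}_E\Gamma)$ is slc, with ample log canonical divisor $H|_E$. Its coefficients, and those on its normalized components, lie in the DCC set $\{1-1/n\}_{n\geq1}\cup\{1\}$. By (F5), the positive numbers $v_i=H^2\cdot E_i$ lie in a uniform DCC set. They satisfy
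$$\sum m_iv_i=D^2.$$

Hence $\sum m_i$ is uniformly bounded. Each $v_i$ is then $D^2$ minus a sum of boundedly many elements of a DCC set. So the possible $v_i$ also satisfy the ascending chain condition, and they form a finite set. The volume $\sum v_i$ therefore takes finitely many values.

By (F5) there is a uniform even integer $r_0$ such that
$$\mathcal O_E(1):=\mathcal O_E\big(r_0(K_E+\operatorname{Diff}_E\Gamma)\big)$$
is very ample. Fix also a uniform power $q$ of $p$ with $q\ge m_i$ for all $i$.

**Step 3: the Cartier index.** By (F4), $r_0H$ is Cartier at the codimension-one points of $E$. It is also Cartier on the generic fibre. So it is Cartier outside a finite set, and there it restricts to $\mathcal O_E(1)$ by adjunction.

The $q$-power Frobenius of $\mathcal X_0$ factors through a morphism $\phi:\mathcal X_0\to E$. Outside the finite set we obtain
$$\mathcal O(qr_0H)|_{\mathcal X_0}\simeq\phi^*\mathcal O_E(1)=:\mathcal A.$$
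Both sheaves are CM of dimension two, so the isomorphism extends to all of $\mathcal X_0$. By Nakayama's lemma, $qr_0H$ is Cartier. Its restriction $\mathcal A$ is ample and globally generated.

**Step 4: uniform vanishing.** Choose general sections $s_0,s_1,s_2$ of $\mathcal O_E(1)$. The sections $\phi^*s_i$ of $\mathcal A$ define a finite morphism $\psi:\mathcal X_0\to\mathbb P^2_k$. As $\mathcal X_0$ is CM, $\mathcal E=\psi_*\mathcal O_{\mathcal X_0}$ is a vector bundle. By flatness of $\mathcal X$ over $R_L$, its Hilbert polynomial is $a\mapsto\chi(X,aqr_0D)$, which is uniform.

Let $C\subset E$ be the reduced curve $s_0=0$. We claim that
$$H^0(\mathcal G_j(-a))=H^0(\mathcal G_j|_C(-a))=0\qquad(a>0).\tag{3}$$
Under (2), the $d$-th power of a section maps to a section of a negative line bundle on the reduced scheme $E$ or $C$. That image is zero. As $C$ is general, in both cases the original section vanishes at the generic points. The sheaves have no embedded points, so the section is zero. This proves (3).

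Let $\ell\subset\mathbb P^2$ be the line corresponding to $\phi^*s_0$. This section acts on each $\mathcal G_j$ as the nonzerodivisor $s_0^q$. Hence $\mathcal O_{\psi^{-1}\ell}$ is filtered by sheaves $\mathcal G_j|_C(-a)$ with $0\le a<q$. Now (3) gives
$$H^0(\mathcal E(-1))=H^0(\mathcal E|_\ell(-1))=0,$$
and therefore $h^0(\mathcal E)\le h^0(\mathcal E|_\ell)\le\operatorname{rk}\mathcal E$.

Kleiman's criterion [HL, Theorem 1.7.8] says that sheaves with a fixed Hilbert polynomial form a bounded family if their successive restrictions along a regular sequence of hyperplanes have bounded $h^0$. It applies to the bundles $\mathcal E$. So there is a uniform $a>0$ with $H^1(\mathcal X_0,\mathcal A^a)=0$.

By Nakayama's lemma, $H^1(\mathcal X,\mathcal O(aqr_0H))=0$, and all sections of $\mathcal A^a$ lift to $\mathcal X$. Thus $r=aqr_0$ works. ∎

## 5. The infimum is attained

We need a form of the maximum modulus principle.

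**Lemma 5.1.** Let $U=\operatorname{Spec}B$ be integral, flat and of finite type over $R$, with $U_0\neq\emptyset$. Let $U^\circ\subset U_K$ be dense and open, and put $\Omega=U(\overline R)\cap U^\circ(\overline K)$.

(a) Every closed point of $U_0$ is the specialization of a point of $\Omega$.

(b) If $f$ is a unit on $U^\circ$ and $\operatorname{val}f$ is bounded below on $\Omega$, then it attains a minimum there.

*Proof.* (a) Let $u$ be the point, and choose $0\ne b\in B$ with $\operatorname{Spec}B[1/\pi b]\subset U^\circ$. The local domain $\mathcal O_{U,u}$ has a prime not containing $\pi b$ whose quotient has dimension one. That quotient is quasi-finite over the henselian ring $R$, hence finite. So it embeds in $\overline R$.

(b) Points of $\Omega$ lift to the normalization, so we may assume $B$ is normal. Suppose $f$ has a pole along a horizontal prime divisor $V(\mathfrak p)$ that meets $U_0$. For each $n$, the ring $B[\pi^{-n}f^{-1}]\subset B_{\mathfrak p}$ maps onto $B/\mathfrak p$, so $\pi$ is not a unit in it. Applying (a) to this ring gives a point of $\Omega$ with $\operatorname{val}f\le-n$. This contradicts boundedness, so there is no such pole.

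Let $\alpha/\beta$, with $\beta>0$, be the minimum of $\operatorname{ord}_Ff/\operatorname{ord}_F\pi$ over the components $F$ of $U_0$. By normality, $f^\beta/\pi^\alpha$ is regular along $U_0$. It is a unit at some closed point of $U_0$. Hence $\operatorname{val}f\ge\alpha/\beta$ on $\Omega$, and equality occurs by (a). ∎

Take $r$ as in Proposition 4.1. After passing to a multiple, $rD$ and $rP$ are very ample. Fix a basis $\sigma=(\sigma_0,\dots,\sigma_n)$ of $H^0(X,rD)$, and let $G=\mathrm{GL}_{n+1,K}$.

For $g\in G(L)$, the basis $g\sigma$ embeds $X_L$ in $\mathbb P^n_L$. Let $\mathcal Y_{g,L}$ be the normalization of its closure in $\mathbb P^n_{R_L}$. Let $A_g$ be the ample polarization for which $g\sigma$ generates $\mathcal O(rA_g)$.

For $L$ large enough, the special fibre of $\mathcal Y_{g,L}$ is reduced by (F6). For such $L$ define
$$\mu(g)=M(\mathcal Y_{g,L},A_g).$$
By Lemma 3.2(b), this is a well-defined function on $G(\overline K)$.

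Lemma 3.1 gives $\mu\ge h_\infty$. Conversely, given $L$, choose $g$ so that $g\sigma$ is an $R_L$-basis of $H^0(\mathcal X_L,rH_L)$. By Proposition 4.1, $(\mathcal Y_{g,L},A_g)=(\mathcal X_L,H_L)$. So $\mu(g)\le h(L)$ by Lemma 3.2(a). Together with Lemma 3.3, this gives
$$\inf_{G(\overline K)}\mu=h_\infty>-\infty.\tag{4}$$

**Proposition 5.2.** The function $\mu$ attains its infimum.

*Proof.* Let $T\subset G$ be an integral closed subscheme. We find a subset of $T(\overline K)$ that contains the points of a dense open subscheme and on which $\mu$ has a minimum. By Noetherian induction, finitely many such subsets cover $G(\overline K)$, which proves the proposition.

**Step 1: a proper family of models.** Let $Z=\operatorname{Supp}(\operatorname{div}\theta)\cup\Gamma$. The embeddings given by $g\sigma$ make $X\times T$ and $Z\times T$ into flat families of subschemes of $\mathcal P\times_R\mathbb P^n_R$. Take the closure of $T$ in the product of the two Hilbert schemes and a projective compactification of $T$ over $R$. Then apply (F6) to the universal family of surfaces. We obtain:

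* an integral, proper, flat $R$-scheme $S$;
* a dense open subset $S^\circ\subset S_K$ with a dominant morphism $g:S^\circ\to T$;
* a flat family $\mathcal V\to S$ with geometrically reduced fibres, finite over $\mathcal P\times\mathbb P^n\times S$ and equal to $X\times S^\circ$ over $S^\circ$;
* a closed subset $\mathcal Z\subset\mathcal V$ with fibres of dimension at most one, equal to $Z\times S^\circ$ over $S^\circ$.

A point $s\in S^\circ(L)$ extends to an $R_L$-point of $S$. The pullback $\mathcal V_s$ has generic fibre $X_L$ and reduced special fibre, so it is a model. It dominates $\mathcal P$ and $\mathcal Y_{g(s),L}$. The latter therefore has reduced special fibre too, and
$$\mu(g(s))=M(\mathcal V_s,A_{g(s)}).$$

Let $\mathcal V^*$ be the smooth locus of $\mathcal V\to S$ minus $\mathcal Z$. It is dense in every fibre. It carries three line bundles: $\mathcal O_{\mathbb P^n}(1)$, $\mathcal O(rP)$ and $\Omega^2_{\mathcal V^*/S}$. Over $S^\circ$ these have nowhere vanishing sections $t_1,t_2,t_3$. The first two are the rational section $1$ of $\mathcal O(rD)$, and $t_3=\theta$.

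Let $F$ be a component of the special fibre of $\mathcal V_s$. The orders of $t_1,t_2,t_3$ along $F$ are the coefficients of $F$ in $rA_{g(s)}$, $rP$ and $\kappa_{\mathcal V_s}$. By (1) and multilinearity, $\mu(g(s))$ is therefore a fixed rational linear combination of functions
$$I(s)=\frac1{e_L}\sum_F\operatorname{ord}_F(t|_{\mathcal V_s})\,(\mathcal B_1\cdot\mathcal B_2\cdot F).$$
Here $t\in\{t_1,t_2,t_3\}$, and $\mathcal B_1,\mathcal B_2$ are relatively very ample line bundles on $\mathcal V$.

**Step 2: locally, $I$ is the valuation of a function.** Fix a closed point $u\in S_0$. By Bertini's theorem, general hyperplane sections for $\mathcal B_1$ and $\mathcal B_2$ cut the fibre over $u$ transversally in finitely many points of $\mathcal V^*$. Lift the hyperplanes to an affine neighbourhood $U$ of $u$, and let $W\subset\mathcal V_U$ be their intersection.

After shrinking $U$, the scheme $W$ is finite étale over $U$ and lies in $\mathcal V^*$, and the line bundle carrying $t$ is trivial on $W$. Using a trivialization, put $f=\operatorname{Norm}_{W/U}(t|_W)$. This is a unit on $U^\circ=U\cap S^\circ$.

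Let $s\in U(R_L)\cap U^\circ(L)$. Then $W_s$ is a disjoint union of sections of $\mathcal V_s$, and exactly $\mathcal B_1\cdot\mathcal B_2\cdot F$ of them meet $F$. Near each of these, $t|_{\mathcal V_s}$ is a unit times $\pi_L^{\operatorname{ord}_Ft}$. Hence $I(s)=\operatorname{val}f(s)$.

**Step 3: conclusion.** Combining the finitely many functions $I$, we cover $S_0$ by finitely many affine open sets $U$ with the following property. On $U(\overline R)\cap U^\circ(\overline K)$ we have
$$\mu\circ g=\tfrac1b\operatorname{val}f_U,$$
where $b$ is a positive integer and $f_U$ is a unit on $U^\circ$.

By (4) and Lemma 5.1, $\mu\circ g$ has a minimum on each of these sets. They cover $S^\circ(\overline K)$ because $S$ is proper. Finally, the image of $S^\circ$ contains a dense open subset of $T$. ∎

## 6. Proof of Theorem A

**The case $(*)$.** By (4) and Proposition 5.2, choose $g$ with $\mu(g)=h_\infty$. Choose $L$ such that $\mathcal Y=\mathcal Y_{g,L}$ has reduced special fibre. For every finite $L'/L$, Lemmas 3.2(b) and 3.1 give
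$$h_\infty=M(\mathcal Y\otimes R_{L'},A_g)\ge h(L')\ge h_\infty .$$
The equality case of Lemma 3.1 shows that $\mathcal Y\otimes R_{L'}=\mathcal X_{L'}$. So the canonical model has reduced special fibre and commutes with all further extensions.

**The general case.** Over $\overline K$, take a log resolution $Y\to X$ of $(X,\Delta)$. Let $\Gamma$ be the reduced sum of the exceptional curves, the components of the strict transform of $\Delta$, and a general sufficiently ample curve. After a finite extension, $(Y,\Gamma)$ is defined over the ground field and satisfies $(*)$. Let $\mathcal Y$ be its model over $L$ given by the first case.

Let $(\mathcal W,\Gamma_{\mathcal W})$ be a $\mathbb Q$-factorial dlt modification of $(\mathcal Y,\Gamma)$. Since $(\mathcal Y,\Gamma+\mathcal Y_0)$ is lc, all lc centres of $(\mathcal Y,\Gamma)$ are horizontal. So the exceptional divisors are horizontal, $\mathcal W_0$ is reduced, and $(\mathcal W,\Gamma_{\mathcal W}+\mathcal W_0)$ is lc.

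Let $\Theta\le\Gamma_{\mathcal W}$ be the strict transform of $\Delta$ plus the horizontal prime divisors that are exceptional over $X_L$. Then $(\mathcal W,\Theta+\mathcal W_0)$ is lc. We may use a log resolution of this pair in the proof of Proposition 2.1. Thus the canonical model $\mathcal X_L$ of $(X,\Delta)$ is the log canonical model of $(\mathcal W,\Theta+\mathcal W_0)$.

In particular, every prime divisor of $\mathcal X_L$ appears on $\mathcal W$. So the special fibre of $\mathcal X_L$ is reduced.

For any finite $L'/L$, the base change of $(\mathcal W,\Gamma_{\mathcal W})$ is crepant over that of $(\mathcal Y,\Gamma)$. It is therefore still lc after adding the special fibre, and the same holds with $\Theta$ in place of $\Gamma_{\mathcal W}$. Log canonical rings commute with this flat base change, so $\mathcal X_{L'}=\mathcal X_L\otimes R_{L'}$. ∎

## 7. Non-normal surfaces and Kollár's condition

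For Theorem B we must glue the models of the normalized components and check base change for every $\omega^{[m]}$. The gluing follows the approach of Kollár [K1, Chapter 5] and Posva [Po]. We give a direct argument that also yields Kollár's condition.

**Lemma 7.1.** Let $(\mathcal Y,\mathcal D)$ be a model as in Theorem A with $\mathcal D$ reduced, and put $H=K_{\mathcal Y}+\mathcal D$. Then $\mathcal O(mH)$ and $\mathcal O(mH-\mathcal D)$ are CM for all $m\in\mathbb Z$.

*Proof.* All lc centres of $(\mathcal Y,\mathcal D)$ are horizontal. Let $y$ be a closed point.

Suppose first that $y\in\mathcal D$. By (F1), every lc centre through $y$ lies in $\mathcal D$, since otherwise $y$ would be an lc centre. By (F4), some multiple $a\mathcal D$ is Cartier on the generic fibre. So near $y$ there is an effective divisor $\mathcal D'\sim a\mathcal D$ containing no lc centre. For small rational $\delta>0$, the boundary
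$$\Theta=(1-\delta)\mathcal D+\tfrac\delta a\mathcal D'$$
is klt and $\mathbb Q$-linearly equivalent to $\mathcal D$. Now (F3a) applies to both sheaves.

If $y\notin\mathcal D$ and $\mathcal Y$ is klt at $y$, then (F3a) applies directly.

In the remaining case, write the index of $K_{\mathcal Y}$ at $y$ as $p^an$ with $p\nmid n$. Let $(\mathcal Y',y')$ be the local cyclic cover of degree $n$ associated with $p^aK_{\mathcal Y}$. It is tame and étale in codimension one. So $(\mathcal Y',\mathcal Y'_0)$ is lc, and $y'$ lies on a one-dimensional minimal lc centre of $\mathcal Y'$. By (F3b) and (F4), $\mathcal Y'$ is CM and $\mathcal Y'_0$ is slc at $y'$.

A dlt modification of $\mathcal Y'$ has only horizontal exceptional divisors, and one of them dominates this centre. It meets the special fibre in a curve over $y'$, which has coefficient one in the different. Thus the normalized pair of $\mathcal Y'_0$ has an lc centre over $y'$.

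By the classification of slc surface singularities [K1, §3.3 and Chapter 5], such a point has index $1,2,3,4$ or $6$. This index also divides $p^a$, so it is $1$. Hence $\mathcal Y'_0$, and therefore $\mathcal Y'$, is Gorenstein at $y'$. It follows that $a=0$. Each $\mathcal O(mK_{\mathcal Y})$ is then locally a direct summand of the CM module $\mathcal O_{\mathcal Y'}$. ∎

**Proposition 7.2.** After a finite extension of $K$, every stable surface $X$ over $K$ extends to a flat family of stable surfaces over $R$ satisfying Kollár's condition.

*Proof.* Let $Y\to X$ be the normalization, $D_Y\subset Y$ the conductor, $C$ the normalization of $D_Y$, and $B$ the different on $C$. Extend $K$ so that these constructions commute with further extensions, all components are geometrically irreducible, and the points of $B$ are rational.

There is a generically free gluing involution $\tau$ of $(C,B)$. A section of $\mathcal O(m(K_Y+D_Y))$ descends to $\omega_X^{[m]}$ exactly when its residue $s$ on $C$ satisfies
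$$\tau^*s=(-1)^ms;\tag{5}$$
see [K1, Proposition 5.8].

Apply Theorem A to the components of $(Y,D_Y)$ and rename the base ring $R$. We obtain a model $(\mathcal Y,\mathcal D)$ with $H=K_{\mathcal Y}+\mathcal D$ ample.

**Step 1: residues.** Let $\mathcal C$ be the normalization of $\mathcal D$. By adjunction, $(\mathcal C,B+\mathcal C_0)$ is lc and $K_{\mathcal C}+B$ is ample. By uniqueness of canonical models, $\tau$ extends to $\mathcal C$.

By (F4), $Z=\lfloor B\rfloor$ is a disjoint union of sections along which $\mathcal C$ is smooth over $R$, and it is disjoint from the rest of $B$. Also by (F4), $\mathcal Y$ and $\mathcal D$ are smooth over $R$ at the generic points of $\mathcal D_0$.

Let $\iota$ be the involution of the set of sections in $Z$ that exchanges the two branches at each node of $D_Y$ and fixes the other sections. Omitting finite pushforwards from the notation, put
$$\mathcal N_m=\mathcal O_{\mathcal C}(mK_{\mathcal C}+\lfloor mB\rfloor),\qquad \mathcal Q_m=\mathcal O(mH)/\mathcal O(mH-\mathcal D).$$
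Taking residues along $Z$ gives a surjection $\mathcal N_m\to\mathcal O_Z=\bigoplus_zRe_z$. We claim that the residue along $\mathcal D$ identifies
$$\mathcal Q_m=\{s\in\mathcal N_m:\operatorname{res}_{\iota z}s=(-1)^m\operatorname{res}_zs\ \text{ for all }z\}.\tag{6}$$

On the generic fibre, check the three cases of (F4). At plt points, (6) is the usual adjunction formula $\mathcal Q_m=\mathcal N_m$. At nodes, $\mathcal Q_m=\omega_{D_Y}^m$. At dihedral points, $2H$ is Cartier and $\mathcal Q_1=\omega_{D_Y}$, so the residue is unrestricted for even $m$ and vanishes for odd $m$.

The two sides of (6) also agree at the generic points of $\mathcal D_0$. Since $\mathcal Q_m$ is CM by Lemma 7.1 and the right side has no embedded points, they agree everywhere.

**Step 2: gluing.** Let $\mathbf R_m\subset H^0(\mathcal Y,mH)$ consist of the sections whose residue satisfies (5). We show that $\mathbf R_m$ has no base points for sufficiently divisible $m$.

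At a point outside $\mathcal D$, use sections vanishing on $\mathcal D$. Given a closed point $c\in\mathcal C$, take $m$ large and divisible. By ampleness there is $s\in H^0(\mathcal N_m)$ with all residues along $Z$ equal to $1$ that vanishes at neither $c$ nor $\tau c$. Then $s\cdot\tau^*s$ is invariant and does not vanish at $c$. It lies in $H^0(\mathcal Q_{2m})$ by (6), and it lifts to $\mathcal Y$ by Serre vanishing.

It follows that $\mathbf R=\bigoplus_{m\ge0}\mathbf R_m$ is finitely generated, and that $\mathcal Y\to\mathcal X:=\operatorname{Proj}\mathbf R$ is finite. The scheme $\mathcal X$ is flat over $R$ with generic fibre $X$.

Since $2$ is invertible, on $\mathcal X$ we can split $\mathcal N_m=\mathcal N_m^+\oplus\mathcal N_m^-$, where $\mathcal N_m^+$ is the eigensheaf defined by (5). The sheaf associated with the shifted module $\mathbf R(m)$ is
$$\mathcal K_m=\ker\big(\mathcal O_{\mathcal Y}(mH)\to\mathcal N_m^-\big).$$
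In particular $\mathcal K_0=\mathcal O_{\mathcal X}$, and $\mathcal K_m$ is an ample line bundle for sufficiently divisible $m>0$.

**Step 3: depth.** By (6), the cokernel of $\mathcal O_{\mathcal Y}(mH)\to\mathcal N_m^-$ is
$$\bigoplus_zRe_z\Big/\big\langle e_z+(-1)^me_{\iota z},\ e_z+(-1)^me_{\tau z}\big\rangle .$$
Each orbit of $\langle\iota,\tau\rangle$ contributes either $R$ or $R/2R=0$. So the cokernel is flat over $R$, and has depth at least one at closed points.

The sheaf $\mathcal N_m^-$ has depth at least two, hence so does the image. By Lemma 7.1, the kernel $\mathcal K_m$ has depth three. Thus every $\mathcal K_m$ is CM, and in particular $\mathcal X$ is CM.

The $S_2$ sheaves $\mathcal K_m$ and $\omega_{\mathcal X/R}^{[m]}$ agree on $X$ and at the generic points of $\mathcal X_0$. Hence they are equal.

**Step 4: the special fibre.** The scheme $\mathcal X_0$ is CM. Away from the image of $\mathcal D$ it equals $\mathcal Y_0$, which is at worst nodal in codimension one.

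The involution $\tau$ is generically free on $\mathcal C_0$, because an involution that is trivial modulo $\pi$ is trivial when $2$ is invertible. By the flatness in Step 3, the description of $\mathcal K_0$ as a kernel commutes with reduction modulo $\pi$. So at the remaining codimension-one points, $\mathcal X_0$ is a smooth surface glued along a smooth curve by a free involution. These points are nodes.

Thus $\mathcal X_0$ is demi-normal, with ample $\mathbb Q$-Cartier canonical class. Its normalized pair is lc by adjunction from $(\mathcal Y,\mathcal D+\mathcal Y_0)$. So $\mathcal X_0$ is a stable surface.

Finally, each $\omega^{[m]}_{\mathcal X/R}$ is flat with $S_2$ fibres, and it is invertible outside a set of codimension two in each fibre. It therefore commutes with arbitrary base change. ∎

**Proof of Theorem B.** The stack is separated and of finite type over $\mathbb Z[1/30]$, with finite diagonal [BMP, §10]. It suffices to check the valuative criterion on complete discrete valuation rings with algebraically closed residue field, allowing extensions. In residue characteristic zero this is known [K2]. In residue characteristic $p>5$ it is Proposition 7.2. So the stack is proper.

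By [P2], the coarse space is projective over $\mathbb Z[1/30]$ provided that inversion of adjunction holds and stable limits exist. The first condition is [BMP, Corollary 10.1], and we have just proved the second. ∎

**Proof of Corollary C.** (1) We may assume the surface $X$ is geometrically connected. Choose a smooth curve $\Gamma$ with $K_X+\Gamma$ ample, and apply Theorem A. The resulting pair $(\mathcal X,\Gamma)$ is plt. So a $\mathbb Q$-factorial dlt modification $\mathcal W$ is small and has the same generic fibre. The pair $(\mathcal W,\mathcal W_0)$ is lc, and $\mathcal W_0$ is slc by (F3a) and (F4).

(2) A Noetherian stack with finite diagonal admits a finite surjection from a scheme [EHKV, Theorem 2.7]. For $\overline{\mathcal M}_{2,v}$, that scheme is proper over $\mathbb Z[1/30]$ by Theorem B. The given point lifts to it over some finite extension $F'$, and then extends over $\mathcal O_{F'}[1/30]$. ∎
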